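\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\HP}{\mathscr P}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Oc}{\mathcal O}
\newcommand{\lec}{\lesssim}
\newcommand{\id}{\mathrm{id}}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Coalescence of two viscous drops]{Coalescence of two viscous drops of general shape in plane Stokes flow: existence, uniqueness and the neck law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two dimensional Stokes flow driven by surface tension when the fluid initially consists of two drops that touch at a point. For circular drops there are explicit solutions, due to Hopper and Richardson. We treat any two drops with real analytic boundaries and a nondegenerate contact. We prove that there is a solution in which the drops merge at once into a single smooth drop, that it is the only such solution up to rigid motions, and that it is stable. The radius $r$ of the neck satisfies $t=\pi(1+O(r))\int_0^r d\xi/\log(8R/\xi)$, where $2/R$ is the sum of the two curvatures at the contact point. In particular $r\sim\pi^{-1}t\log(1/t)$, whatever the shapes of the drops.
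\end{abstract}

\maketitle

\section{Introduction}

Viscous sintering is the motion of a very viscous liquid under the tension of its own surface. We take the liquid to be two dimensional and incompressible, we neglect inertia and the surrounding gas, and we set the viscosity and the surface tension equal to $1$. If the liquid occupies the region $\Omega(t)$ at time $t$, its velocity $u$ and pressure $p$ satisfy
\begin{equation}\label{stokes}
\begin{cases}
\Delta u=\nabla p,\qquad \operatorname{div}u=0 &\text{in }\Omega(t),\\
(\nabla u+\nabla u^T-pI)\,n=-\kappa n &\text{on }\partial\Omega(t),\\
V=u\cdot n &\text{on }\partial\Omega(t).
\end{cases}
\end{equation}
Here $n$ is the outward unit normal, $\kappa$ is the curvature, positive for a disc, and $V$ is the normal velocity of the interface. The system is invariant under time dependent rigid motions, so it determines $\Omega(t)$ only up to congruence.

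The basic event in sintering is the merging of two drops, and its study goes back to Frenkel \cite{fr}. Hopper \cite{ho} found an explicit solution of \eqref{stokes} starting from two equal touching discs. Richardson extended it to unequal discs \cite{ri1} and to arrays of discs \cite{ri2}. In these solutions the neck between the drops grows like $\pi^{-1}t\log(1/t)$. Eggers, Lister \& Stone \cite{els} argued by asymptotic methods that this law is decided in a neighborhood of the neck, and so carried it over to spheres.

The rigorous theory of the Cauchy problem has developed separately. Prokert \cite{pr} and G\"unther \& Prokert \cite{gp} proved local existence and uniqueness for regular drops, and stability of the round drop. Escher \& Prokert \cite{ep} showed that the interface becomes analytic instantly. Matioc \& Prokert \cite{mp} obtained wellposedness for graphs in $H^s$, $s>3/2$. For the Navier--Stokes equations, solutions whose interface comes into contact with itself were constructed in \cite{cs,gg}; these solutions stop at the time of contact.

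All of these wellposedness results require an embedded initial interface, and the explicit solutions cited above start from circles. This leaves the following question, which to our knowledge has been open: when two drops of general shape touch, does \eqref{stokes} determine how they merge, and is the neck law the same as for discs?

The difficulty is that no parametrization of the interface stays regular as $t\to0$. When the neck has radius $r$, the curvature at its two ends is of order $r^{-3}$ and their speed is of order $\log(1/r)$. The derivative of the Riemann mapping almost vanishes at these two points, and one whole drop corresponds to an arc of length of order $r^2$.

In seeking wellposedness for singular data we follow the work of Wu \cite{wu} on water waves with angled crests, which builds on Kinsey \& Wu \cite{kw}; see \cite{apw} for an application to the Muskat problem. In \cite{wu} the factor $1/\Psi'$, with $\Psi$ the Riemann mapping, is allowed to degenerate. It is kept as a weight, and bounds are imposed only on holomorphic quantities that stay regular at the singularity. Because the points of degeneracy move with the solution, two solutions are compared not by direct subtraction, but through the maps $h$ from the Lagrangian to the Riemann mapping variable. The outcome is a stability inequality whose constant does not depend on the degeneracy, and this inequality yields wellposedness for singular data.

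Our argument for \eqref{stokes} has a similar outline, with different estimates. The regular quantities are the holomorphic moments of the two halves of the drop, each taken in its own Riemann mapping variable. They are transported by a flow $h$ driven by the weight $1/|\Psi'|$. We compare two solutions through their maps $h$, at equal values of the neck parameter rather than at equal times, and after aligning the near-zeros of $\Psi'$. The resulting inequality is uniform down to a neck of width zero. It lets us answer both parts of the question affirmatively, for all analytic drops with a nondegenerate contact (Theorem~\ref{main}).

Three further ingredients are classical. The moment form of \eqref{stokes} is due to Hopper and Richardson \cite{ho,ri1}; see also \cite{dg,chk,tv}. The recovery of a conformal map from its moments through the Bergman kernel belongs to the theory of quadrature domains \cite{as}. The gluing $w_1w_2=-\mu$ is the usual description of a Riemann surface near a node \cite{fay}.

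\subsection{Outline of the paper}
In \S\ref{prelim} we derive the equation in the Riemann mapping variable and show that it is equivalent to \eqref{stokes}. The results are stated in \S\ref{results}. In \S\ref{proof1} we construct drops with a thin neck from their moments, and in \S\ref{proof2} we prove the stability inequality. The main theorem is proved in \S\ref{proof3}. Appendix~\ref{app} contains two elementary estimates.

\subsection{Notation and convention}
We identify $\R^2$ with $\mathbb C$, and write $dA$ for area, $\HP$ for the upper half plane, and $f^*(w)=\overline{f(\bar w)}$. For $\rho>0$ let
$$K_\rho=\{w\in\mathbb C\cup\{\infty\}:\ |w-i|\le\rho|w+i|\}.$$
Thus $K_1=\HP\cup\R\cup\{\infty\}$. If $\rho<1$, $K_\rho$ is a compact disc in $\HP$, and if $\rho>1$ it is a neighborhood of $K_1$. Let $\A_\rho$ be the space of functions continuous on $K_\rho$ and holomorphic inside, with the supremum norm. For $\rho<1$ let $\M_\rho$ be the real Banach space of bounded linear functionals $\nu$ on $\A_\rho$ with $\nu(1)\in\R$.

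Let $\Oc$ be the space of functions holomorphic in $\HP$ and $C^\infty$ on $K_1$, including at $\infty$. A map $\Psi\in\Oc$ is \emph{regular} if $(w+i)^2\Psi'$ has no zero on $K_1$. A \emph{field} is a function $B$ with $B/(w+i)^2\in\Oc$. We put
$$\langle f,g\rangle=\frac1\pi\int_\HP f'\,\overline{g'}\,dA,\qquad
N_\Psi(g)=\frac1\pi\int_\HP g\,|\Psi'|^2\,dA,$$
and call $N_\Psi$ the \emph{moment functional} of $\Psi$. Throughout,
$$\mu=\lambda^2,\qquad \iota(w)=-\mu/w.$$
For $\mu>0$, $\iota$ is an involution of $\HP$ that exchanges $i$ and $i\mu$ and preserves $\langle\cdot,\cdot\rangle$.

A \emph{smooth solution} of \eqref{stokes} is one for which $\Omega(t)=\Psi(\HP,t)$, where $\Psi(\cdot,t)$ is regular and one-to-one on $K_1$, and, in each $C^k$ norm, $\Psi$ is $C^1$ in $t$ and $(u,p)\circ\Psi$ is continuous in $t$. The constants in $\lec$, $\approx$ and $O(\cdot)$ depend only on the initial drops and on the radii fixed in \S\ref{data}.

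\section{Preliminaries}\label{prelim}

\subsection{The velocity on the interface}

\begin{lemma}\label{goursat}
Let $\Omega$ be a smooth Jordan domain. If $(u,p)$ is smooth on $\bar\Omega$ and satisfies the first two lines of \eqref{stokes}, then there is a holomorphic $H$, smooth on $\bar\Omega$, with $u=H+n/2$ on $\partial\Omega$, $p=-2\Re H'$, and
\begin{equation}\label{pressure}
\int_\Omega p\,g\,dA=\frac12\oint_{\partial\Omega}g\,ds\qquad\text{for all holomorphic }g\in C^\infty(\bar\Omega).
\end{equation}
Conversely, every such $H$ for which $p=-2\Re H'$ satisfies \eqref{pressure} arises in this way.
\end{lemma}

\begin{proof}
The solutions of the first line of \eqref{stokes} are $u=-a+z\overline{a'}+\bar b$, $p=4\Re a'$, with $a,b$ holomorphic (Goursat's representation). Orient $\partial\Omega$ counterclockwise, so that $n=-iz_s$ and $-\kappa n=i\partial_sn$. The normal stress is
$$-pn+2(\partial_{\bar z}u)\,\bar n=2i\,\partial_s(a+z\overline{a'}+\bar b).$$
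Adding one constant to both $a$ and $\bar b$ does not change $u$. So the stress condition can be written $a+z\overline{a'}+\bar b=n/2$, and then $u=H+n/2$ on $\partial\Omega$ with $H=-2a$.

Given $a$, such a $b$ exists if and only if $\oint(\bar n/2-\bar a-\bar za')g\,dz=0$ for all holomorphic $g$. Since $\bar n\,dz=i\,ds$ and $\oint(\bar a+\bar za')g\,dz=i\int pg\,dA$, this is \eqref{pressure}.
\end{proof}

\subsection{The equation in the Riemann mapping variable}

\begin{proposition}\label{moment}
Let $\Psi(\cdot,t)$ be a $C^1$ family of regular maps, one-to-one on $K_1$. The domains $\Omega(t)=\Psi(\HP,t)$ form a smooth solution if and only if there is a continuous family of fields $B$ such that
\begin{equation}\label{momenteq}
\Im B=\frac1{2|\Psi'|}\ \text{ on }\R,\qquad \frac d{dt}N_\Psi(g)=N_\Psi(Bg')\ \text{ for all }g\in\Oc.
\end{equation}
In this case $\Psi_t+B\Psi'=H\circ\Psi$. For $s<t$ the flow $\chi_{s,t}$ of $H$ maps $\overline{\Omega(s)}$ into $\Omega(t)$, is holomorphic and one-to-one in $\Omega(s)$, and
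\begin{equation}\label{transport}
\int_{\Omega(t)}g\,dA=\int_{\Omega(s)}g\circ\chi_{s,t}\,dA\qquad\text{for all holomorphic }g\in C^\infty(\overline{\Omega(t)}).
\end{equation}
\end{proposition}

\begin{proof}
The relation $\Psi_t+B\Psi'=H\circ\Psi$ determines each of $B$, $H$ from the other. Since $n=-i\Psi'/|\Psi'|$, it gives $V=H\cdot n+|\Psi'|\Im B$. So the first equation in \eqref{momenteq} says that $V=H\cdot n+1/2$. Assume this, and let $\tilde g=g\circ\Psi^{-1}$ and $p=-2\Re H'=-\operatorname{div}H$. Then $\tilde g_t+H\tilde g_z=(Bg')\circ\Psi^{-1}$, and by the divergence theorem
$$\frac d{dt}\int_{\Omega(t)}\tilde g\,dA=\pi N_\Psi(Bg')-\int_{\Omega(t)}p\tilde g\,dA+\frac12\oint_{\partial\Omega(t)}\tilde g\,ds.$$
Thus the second equation in \eqref{momenteq} is equivalent to \eqref{pressure}, and the first assertion follows from Lemma~\ref{goursat}.

The field $B$ points strictly into $\HP$ on the boundary of $K_1$. Hence its flow $h_{s,t}$ maps $K_1$ into $\HP$, and $\Psi$ conjugates it to $\chi_{s,t}$. The function $g_s=g\circ h_{s,t}$ satisfies $\partial_sg_s+Bg_s'=0$, so $N_{\Psi(s)}(g_s)$ is independent of $s$. This is \eqref{transport}.
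\end{proof}

\subsection{Two Riemann mapping variables}\label{gauge}
Let $\Psi$ be regular and $0<\mu<1$. We use the two maps
$$\Psi^{(1)}=\Psi,\qquad\Psi^{(2)}=\Psi\circ\iota,$$
centered at the points $\Psi(i)$ and $\Psi(i\mu)$, and the weights $f_j=1/(2|\Psi^{(j)\prime}|)$ on $\R$. Two fields with the same imaginary part on $\R$ differ by a real polynomial of degree at most two. So there is exactly one field $B_j$ with
\begin{equation}\label{normal}
\Im B_j=f_j\ \text{ on }\R,\qquad B_j(i)=0,\qquad \Re B_j(i\mu)=0,
\end{equation}
namely
\begin{equation}\label{B}
B_j(w)=\frac{1+w^2}\pi\int_\R\Big(\frac1{\alpha-w}-\frac\alpha{\alpha^2+\mu^2}\Big)\frac{f_j(\alpha)}{1+\alpha^2}\,d\alpha .
\end{equation}
We have $B_1(i\mu)=2i\lambda\Lambda$, where
\begin{equation}\label{Lambda}
\Lambda=\frac{\lambda(1-\mu^2)}{2\pi}\int_\R\frac{f_1(\alpha)\,d\alpha}{(1+\alpha^2)(\alpha^2+\mu^2)}>0.
\end{equation}

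Suppose now that $\Psi$ and $\lambda$ depend on $t$ and that $\dot\lambda=\Lambda$, that is, $B_1(i\mu)=i\dot\mu$. Then
\begin{equation}\label{conj}
\dot w=B_1(w)\qquad\text{if and only if}\qquad \dot v=B_2(v),\quad\text{where } v=\iota(w).
\end{equation}
Indeed, $\dot w=B_1(w)$ is equivalent to $\dot v=(\dot\mu/\mu)v+(v^2/\mu)B_1(-\mu/v)$, and this field satisfies \eqref{normal} with $j=2$.

\subsection{Recovering the map from its moments}

\begin{lemma}\label{inj}
Two regular maps with the same moment functional differ by a rigid motion.
\end{lemma}

\begin{proof}
Take $g=\log(\tilde\Psi'/\Psi')\in\Oc$. The real part of $N_{\tilde\Psi}(g)=N_\Psi(g)$ is
$$\int_\HP(\log|\tilde\Psi'|-\log|\Psi'|)(|\tilde\Psi'|^2-|\Psi'|^2)\,dA=0.$$
Hence $|\tilde\Psi'|=|\Psi'|$, and $\tilde\Psi'/\Psi'$ is a constant of modulus one.
\end{proof}

For $\nu\in\M_\rho$ and $U\in\A_\rho$ without zeros, define $T=T(\nu,U)$ by
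$$T^*(w)=\nu\Big[\,\omega\mapsto\Big(\frac1{w-\omega}+\frac1\omega\Big)\frac1{U(\omega)}\Big].$$
Then $T(0)=0$ and $T\in\A_q$ for every $q<1/\rho$. The Bergman formula $f'(\omega)=-\frac1\pi\int_\HP f'(w)(\omega-\bar w)^{-2}dA(w)$ gives
\begin{equation}\label{dual}
\langle f,T(\nu,U)\rangle=\nu(f'/U),\qquad f\in\Oc.
\end{equation}

\begin{lemma}\label{rep}
Let $\Psi$ be regular, $0<\mu<1$, $\nu_1,\nu_2\in\M_\rho$, and $\Psi_j=T(\nu_j,\Psi^{(j)\prime})$. Then
\begin{equation}\label{split}
N_\Psi(g)=\nu_1(g)+\nu_2(g\circ\iota)\qquad\text{for all }g\in\Oc
\end{equation}
if and only if $\Psi-\Psi_1-\Psi_2\circ\iota$ is constant. In particular, if $N_\Psi\in\M_\rho$, then $\Psi-\Psi(0)=T(N_\Psi,\Psi')$.
\end{lemma}

\begin{proof}
As $f$ runs through $\Oc$, so does $g=f'/\Psi'$. We have $\langle f,\Psi\rangle=N_\Psi(g)$, while by \eqref{dual}
$$\langle f,\Psi_1+\Psi_2\circ\iota\rangle=\langle f,\Psi_1\rangle+\langle f\circ\iota,\Psi_2\rangle=\nu_1(g)+\nu_2(g\circ\iota).$$
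The last assertion is the case $\nu_2=0$.
\end{proof}

\section{Wellposedness for two touching drops}\label{results}

\subsection{The initial data}\label{data}
Let $\Omega_1,\Omega_2$ be bounded domains whose boundaries are regular real analytic Jordan curves, with $\bar\Omega_1\cap\bar\Omega_2=\{0\}$. Put $\Omega_0=\Omega_1\cup\Omega_2$. The curvatures at $0$ necessarily satisfy $\kappa_1+\kappa_2\ge0$. We assume that the contact is nondegenerate:
\begin{equation}\label{nondeg}
\frac2R:=\kappa_1+\kappa_2>0.
\end{equation}
No convexity or symmetry is assumed. Analyticity is natural here, since drops that evolve separately for some time before they meet are analytic when they do \cite{ep}.

After a rotation we can choose Riemann mappings $\Psi_j^0:\HP\to\Omega_j$ with
$$\Psi_j^0(0)=0,\qquad \Psi_1^{0\prime}(0)=1,\qquad\Psi_2^{0\prime}(0)=-1.$$
Then $\kappa_1=\Im\Psi_1^{0\prime\prime}(0)$ and $\kappa_2=-\Im\Psi_2^{0\prime\prime}(0)$. Let $z_j=\Psi_j^0(i)$. Choose $\rho_*<1$ with $\Psi_j^0\in\A_{1/\rho_*}$. By Green's formula and a shift of the contour,
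$$\nu_j^0(g):=N_{\Psi_j^0}(g)=\frac1{2\pi i}\oint_{\partial K_{\rho_*}}g\,\Psi_j^{0\prime}\,\Psi_j^{0*}\,dw,$$
so $\nu_j^0\in\M_{\rho_*}$. We fix radii
$$\rho_*\le\rho_0<\rho<\rho_1<1<q<1/\rho_1,$$
where $\rho_0$ is the constant in Lemma~\ref{compact}. It depends only on the initial data, and its value matters only for uniqueness.

\begin{definition}\label{def}
A \emph{coalescing solution} is a smooth solution $\Omega(t)$, $0<t<T$, such that, as $t\to0$, $\partial\Omega(t)\to\partial\Omega_0$ in the Hausdorff distance and the area of $\Omega(t)\triangle\Omega_0$ tends to $0$.
\end{definition}

No bound on the curvature, the perimeter or the velocity is imposed as $t\to0$.

\subsection{Drops with a thin neck}

\begin{proposition}\label{static}
There are a ball $\mathcal N\subset\M_{\rho_1}^2$ centered at $\nu^0=(\nu_1^0,\nu_2^0)$, a number $\lambda_0>0$, and smooth maps $(\nu,\mu)\mapsto\Psi_j\in\A_q$, defined for $\nu\in\mathcal N$ and $|\mu|\le\lambda_0^2$, with the following properties. We have $\Psi_j(0)=0$, and $\Psi_j=\Psi_j^0$ at $(\nu^0,0)$. For $0<\lambda\le\lambda_0$ the map
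$$\Psi[\nu,\lambda]:=\Psi_1+\Psi_2\circ\iota$$
is regular, is one-to-one on $K_1$, and satisfies \eqref{split}.
\end{proposition}

\subsection{A stability inequality}
Let $\sigma\in\M_\rho^2$ and $\lambda_*\ge0$. For $h_1,h_2\in\A_\rho$ close to the identity, put $\nu_j(g)=\sigma_j(g\circ h_j)$, and let $B_j$ and $\Lambda$ be given by \eqref{B} and \eqref{Lambda} with $\Psi=\Psi[\nu,\lambda]$. Consider the system
\begin{equation}\label{ode}
\frac{dh_j}{d\lambda}=\frac{B_j\circ h_j}\Lambda,\qquad\frac{dt}{d\lambda}=\frac1\Lambda,\qquad h_j(\lambda_*)=\id,\quad t(\lambda_*)=0.
\end{equation}

\begin{theorem}[Uniform lifespan and stability]\label{stab}
There are $\varepsilon,\lambda_1>0$ such that, if $\|\sigma-\nu^0\|_{\M_\rho^2}\le\varepsilon$ and $0\le\lambda_*<\lambda_1$, then \eqref{ode} has a unique solution on $[\lambda_*,\lambda_1]$, and $\|h_j-\id\|\lec\lambda$. The maps $\Psi(\lambda)=\Psi[\nu(\lambda),\lambda]$, as functions of $t\in(0,t(\lambda_1))$, give a smooth solution of \eqref{stokes}. If $(\tilde\sigma,\tilde\lambda_*)$ is a second such pair, then for $\max(\lambda_*,\tilde\lambda_*)<\lambda\le\lambda_1$,
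\begin{equation}\label{stability}
\sup_{K_1}|\Psi(\lambda)-\tilde\Psi(\lambda)|+|t(\lambda)-\tilde t(\lambda)|\lec\|\sigma-\tilde\sigma\|_{\M_\rho^2}+|\lambda_*-\tilde\lambda_*|.
\end{equation}
\end{theorem}

The case $\lambda_*=0$ corresponds to touching drops, and $\lambda_*>0$ to drops already joined by a thin neck. Thus \eqref{stability} controls both a change in the shapes of the drops and a regularization of the contact.

\subsection{Existence, uniqueness and the neck law}
For a small fixed $\delta>0$, let $\Gamma_\pm(t)$ be the part of $\partial\Omega(t)$ in $\{|z|\le\delta,\ \pm\Re z>0\}$. The \emph{neck radius} is $r(t)=\frac12\operatorname{dist}(\Gamma_+(t),\Gamma_-(t))$.

\begin{theorem}[Coalescence]\label{main}
Let the data be as in \S\ref{data}.

1. There are $T>0$ and a coalescing solution $\Omega(t)$ on $(0,T)$. Its boundary is real analytic for each $t$.

2. For this solution, as $t\to0$,
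\begin{equation}\label{law}
t=\pi\,(1+O(r))\int_0^{r}\frac{d\xi}{\log(8R/\xi)},\qquad
\max_{\partial\Omega(t)}|\kappa|=\frac{4R^2}{r^3}\,(1+O(r)).
\end{equation}
In particular $r(t)=\dfrac t\pi\Big(\log\dfrac1t-\log\log\dfrac1t+O(1)\Big)$.

3. If $\tilde\Omega(t)$, $0<t<\tilde T$, is any coalescing solution with the same data, then $\tilde\Omega(t)$ is congruent to $\Omega(t)$ for all $0<t<\min(T,\tilde T)$.
\end{theorem}

\begin{remark}
Up to a relative error $O(r)$, the shapes of the drops enter \eqref{law} only through $R$. For two discs of radius $R$, \eqref{law} agrees with the small time expansion of Hopper's solution.

The uniqueness statement concerns solutions in which the fluid is a single Jordan domain. It does not address motions in which the drops stay apart or trap bubbles. We do not treat degenerate contacts or boundaries that are not analytic.
\end{remark}

\section{The proof of Proposition~\ref{static}}\label{proof1}

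We shrink $\mathcal N$ and $\lambda_0$ finitely many times without further mention. In particular, the finitely many derivatives in $(\nu,\lambda)$ that we use are bounded.

\subsection{Solving for $\Psi_1$ and $\Psi_2$}
For $\Psi_1,\Psi_2\in\A_q$ vanishing at $0$, put $c_j=\Psi_j'(0)$ and
$$U_1(w)=\Psi_1'(w)+\frac\mu{w^2}\Psi_2'\Big(-\frac\mu w\Big),\qquad
U_2(w)=\Psi_2'(w)+\frac\mu{w^2}\Psi_1'\Big(-\frac\mu w\Big).$$
These are elements of $\A_{\rho_1}$ that depend smoothly on $(\Psi_1,\Psi_2,\mu)$ for $\mu$ near $0$. They have no zeros in $K_{\rho_1}$ when $(\Psi_1,\Psi_2,\mu)$ is near $(\Psi_1^0,\Psi_2^0,0)$. For $\mu>0$ and $\Psi=\Psi_1+\Psi_2\circ\iota$ we have $U_j=\Psi^{(j)\prime}$.

By Lemma~\ref{rep} we want to solve $\Psi_j=T(\nu_j,U_j)$. At $\mu=0$ these equations decouple, and each drop can be rotated freely. We need a condition that fixes the relative rotation. Choose $\rho_2\in(1/q,1)$ and let
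$$Q=\frac1{2\pi i}\oint_{\partial K_{\rho_2}}\Psi_2'\Big(-\frac\mu w\Big)\Psi_1^*(w)\,\frac{dw}{w^2}.$$
This is smooth in $(\Psi_1,\Psi_2,\mu)$ near $\mu=0$. By Green's formula and a shift of the contour, $\langle\Psi_2\circ\iota,\Psi_1\rangle=\mu Q$ for $\mu>0$. At $\mu=0$, the residue theorem outside $K_{\rho_2}$ gives $Q=-c_2\bar c_1$.

We introduce two real unknowns $\tau_1,\tau_2$ and consider
\begin{equation}\label{ift}
(1+i\tau_j)\Psi_j=T(\nu_j,U_j),\quad j=1,2,\qquad \Im c_1=0,\qquad\Im Q=0.
\end{equation}
At $(\nu,\mu)=(\nu^0,0)$ this is solved by $\Psi_j=\Psi_j^0$, $\tau_j=0$, by Lemma~\ref{rep}. Since $T$ takes values in $\A_{q'}$ for some $q'>q$, the linearization in $(\Psi_1,\Psi_2,\tau_1,\tau_2)$ is the identity plus a compact real linear operator.

We show that the linearization is injective. Let $(\delta\Psi_j,\delta\tau_j)$ be in its kernel, and write $\delta\Psi_j'=\gamma_j\Psi_j^{0\prime}$. Pair the linearized equation with $f$, where $f'=g\Psi_j^{0\prime}$. By \eqref{dual} and $\nu_j^0=N_{\Psi^0_j}$,
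$$\int_\HP g\,(\bar\gamma_j+\gamma_j-i\,\delta\tau_j)\,|\Psi_j^{0\prime}|^2\,dA=0\qquad\text{for all }g\in\Oc.$$
Taking $g=1$ gives $\delta\tau_j=0$. Taking $g=\gamma_j$ then gives $\Re\gamma_j=0$, so $\gamma_j=i\vartheta_j$ with $\vartheta_j$ a real constant. The last two equations in \eqref{ift} linearize to $\vartheta_1=0$ and $\vartheta_2-\vartheta_1=0$. So the kernel is trivial. The implicit function theorem now gives a solution of \eqref{ift} that is smooth in $(\nu,\mu)$.

For $\mu>0$ the numbers $\tau_j$ vanish. Indeed, \eqref{dual} with $f=\Psi^{(j)}$ gives
$$(1-i\tau_j)\langle\Psi^{(j)},\Psi_j\rangle=\nu_j(1)\in\R,$$
and $\langle\Psi^{(j)},\Psi_j\rangle=\langle\Psi_j,\Psi_j\rangle+\mu Q$ is real and positive, because $Q$ is real. So \eqref{split} will follow from Lemma~\ref{rep} once we know that $\Psi$ is regular. We record from \eqref{ift} that
\begin{equation}\label{tangent}
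c_1\in\R,\qquad\Im c_2=O(|\mu|).
\end{equation}

\subsection{The zeros of $\Psi'$}\label{zeros}
On the annulus $1/4\le|s|\le4$ let
$$G(s)=\Psi'(\lambda s)=\Psi_1'(\lambda s)+s^{-2}\Psi_2'(-\lambda/s).$$
The right hand side is smooth in $(\nu,\lambda)$ through $\lambda=0$. There it equals $c_1+c_2s^{-2}$, where $c_1$ and $-c_2$ are real and close to $1$. Hence $G$ has exactly two zeros $s_\pm$ in the annulus. They are simple, close to $\pm1$, smooth in $(\nu,\lambda)$, and real when $\lambda=0$. Therefore
\begin{equation}\label{e}
\Im s_\pm=-\lambda e_\pm(\nu,\lambda),\qquad\text{with }e_\pm\text{ smooth}.
\end{equation}
At $\nu=\nu^0$ we have
$$G(s)=1-s^{-2}+\lambda\big(s\,\Psi_1^{0\prime\prime}(0)-s^{-3}\Psi_2^{0\prime\prime}(0)\big)+O(\lambda^2),$$
so $s_\pm=\pm1-\frac\lambda2\big(\Psi_1^{0\prime\prime}(0)-\Psi_2^{0\prime\prime}(0)\big)+O(\lambda^2)$. By \eqref{nondeg},
\begin{equation}\label{e0}
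e_\pm(\nu^0,0)=\frac{\kappa_1+\kappa_2}2=\frac1R>0.
\end{equation}
So $e_\pm\approx1$, and for $\lambda>0$ both zeros lie in the open lower half plane.

Next let $w\in K_1$, $|w|\ge2\lambda$. We have $|\Psi_1'(w)|\approx(1+|w|^2)^{-1}$, and the second term of $U_1$ is at most $\frac54\mu|w|^{-2}$ in modulus. This is at most $\frac12|\Psi_1'(w)|$. Indeed, in a small fixed neighborhood of $0$ we have $|\Psi_1'|\ge3/4$ and $\mu|w|^{-2}\le1/4$, and outside it the ratio of the two terms is $O(\mu)$. The same argument applies to $U_2$. Hence
\begin{equation}\label{outer}
|\Psi^{(j)\prime}(w)|\approx\frac1{1+|w|^2},\qquad|D_\nu\Psi^{(j)\prime}(w)|\lec\frac1{1+|w|^2},\qquad w\in K_1,\ |w|\ge2\lambda.
\end{equation}
Since $\iota$ exchanges $\{|w|\ge2\lambda\}$ and $\{|w|\le\lambda/2\}$, we conclude that $\Psi$ is regular.

\subsection{The interface does not intersect itself}
By the argument principle it suffices to show that $\Psi$ is one-to-one on $\R\cup\{\infty\}$. If this fails however small $\mathcal N$ and $\lambda_0$ are, there are sequences $\nu\to\nu^0$, $\lambda\to0$ and $x\ne y$ with $\Psi(x)=\Psi(y)$.

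Away from $0$, $\Psi^{(j)}$ converges in $C^1$ to the embedding $\Psi_j^0$. Along a subsequence there are three possibilities for $x$.
\begin{itemize}
\item[(a)] $x$ stays away from $0$, and $\Psi(x)$ tends to a point of $\partial\Omega_1\setminus\{0\}$.
\item[(b)] $\iota(x)$ stays away from $0$, and $\Psi(x)$ tends to a point of $\partial\Omega_2\setminus\{0\}$.
\item[(c)] $x\to0$ and $\iota(x)\to0$, and $\Psi(x)\to0$.
\end{itemize}
The point $y$ must be of the same type as $x$, and the $C^1$ convergence excludes (a) and (b). So $x$, $y$, $x'=\iota(x)$ and $y'=\iota(y)$ all tend to $0$.

Write $\Psi_j[x,y]=(\Psi_j(x)-\Psi_j(y))/(x-y)$. The equation $\Psi(x)=\Psi(y)$ reads
$$xy\,\Psi_1[x,y]=-\mu\,\Psi_2[x',y'].$$
It follows that $xy/\mu\to1$. Hence $x$ and $y$ have the same sign, $x'+y'=-(1+o(1))(x+y)$, and each of $\mu$, $x^2+y^2$, $x'^2+y'^2$ is $O((x+y)^2)$. Now take arguments of both sides. Since $\Psi_j[x,y]=c_j+\frac12\Psi_j''(0)(x+y)+O(x^2+y^2)$, \eqref{tangent} gives
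$$(\kappa_1+o(1))(x+y)=(\kappa_2+o(1))(x'+y')+O((x+y)^2).$$
Dividing by $x+y$ yields $\kappa_1+\kappa_2=0$, contrary to \eqref{nondeg}. This proves Proposition~\ref{static}.\qed

\section{The proof of Theorem~\ref{stab}}\label{proof2}

\subsection{Controlling $B_j$ and $\Lambda$}
The weights $f_j$ have two sharp peaks, whose positions depend on $\nu$. Because of this, estimating $D_\nu f_j$ pointwise would lose a power of $\lambda$. The loss disappears when the peaks are aligned before differentiating.

\begin{lemma}\label{weights}
Let $\Psi=\Psi[\nu,\lambda]$, with $\nu\in\mathcal N$ and $0<\lambda\le\lambda_0$, and let $\ell=\log(1/\lambda)$. Then
$$\Lambda\approx\ell,\qquad |D_\nu\Lambda|+\|B_j\|_{\A_{\rho_1}}+\|D_\nu B_j\|_{\A_{\rho_1}}\lec\ell.$$
\end{lemma}

\begin{proof}
We take $j=1$. The case $j=2$ is the same, with the zeros $-1/s_\pm$ in place of $s_\pm$. Let $\eta(s)$ be a smooth cutoff, $0\le\eta\le1$, supported in $1/3<|s|<3$ and equal to $1$ for $1/2\le|s|\le2$. We split the integrals \eqref{B} and \eqref{Lambda} by means of $\eta(\alpha/\lambda)$.

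Where $\eta(\alpha/\lambda)\ne1$, we apply \eqref{outer}, with $j=1$ for $|\alpha|\ge2\lambda$ and with $j=2$ for $|\alpha|\le\lambda/2$. This gives
\begin{equation}\label{fouter}
f_1(\alpha)\approx\frac{(1+\alpha^2)(\alpha^2+\mu^2)}{\alpha^2+\mu},\qquad|D_\nu f_1|\lec f_1.
\end{equation}
So this part of $\Lambda$, and its derivative, are $\lec\lambda\int(\alpha^2+\mu)^{-1}d\alpha\lec1$. The kernel in \eqref{B} equals
$$\frac{\mu^2+\alpha w}{(\alpha-w)(\alpha^2+\mu^2)}.$$
So for $w\in K_{\rho_1}$ this part of $B_1(w)$, and its derivative, are
$$\lec\int_\R\frac{(\mu^2+|\alpha|)\,d\alpha}{(1+|\alpha|)(\alpha^2+\mu)}\lec\ell.$$

In the remaining part we put $\alpha=\lambda s$. Then $f_1=1/(2|G(s)|)$, and
$$\frac{\lambda\,d\alpha}{\alpha^2+\mu^2}=\frac{ds}{s^2+\lambda^2},\qquad
\frac{(\mu^2+\alpha w)\,d\alpha}{(\alpha-w)(\alpha^2+\mu^2)}=\frac{(\lambda^3+sw)\,ds}{(\lambda s-w)(s^2+\lambda^2)}.$$
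The function $G(s)/((s-s_+)(s-s_-))$ is smooth in $(s,\nu,\lambda)$ and bounded away from zero. So each of the two integrals has the form
$$\sum_\pm\int\frac{\gamma_\pm(s;\nu)}{|s-s_\pm|}\,ds,$$
where $\gamma_\pm$ is supported in $1/3<\pm s<3$, and $\gamma_\pm$, $\partial_s\gamma_\pm$, $D_\nu\gamma_\pm$ are bounded uniformly in $\lambda$ and $w$. The upper bounds now follow from \eqref{e}, \eqref{e0} and Lemma~\ref{A1}. Finally, the integrand of $\Lambda$ is positive, and its part with $|s-1|<1/2$ is $\gtrsim\int_{1/2}^{3/2}|s-s_+|^{-1}ds\gtrsim\ell$.
\end{proof}

\subsection{Solving the system \eqref{ode}}
Fix $\rho'\in(\rho,\rho_1)$. Take $\varepsilon$, and a closed ball $\mathcal B\subset\A_\rho^2$ centered at $(\id,\id)$, so small that for $h\in\mathcal B$ we have $h_j(K_\rho)\subset K_{\rho'}$ and $\nu\in\mathcal N$. By the Cauchy estimates,
$$\|\nu-\tilde\nu\|_{\M_{\rho_1}^2}\lec\|\sigma-\tilde\sigma\|_{\M_\rho^2}+\|h-\tilde h\|_{\A_\rho^2},$$
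and $B_j$ is Lipschitz on $K_{\rho'}$ with constant $O(\ell)$.

By Lemma~\ref{weights}, the factors $\ell$ cancel in \eqref{ode}. The right hand sides are continuous for $\lambda>0$, and they are bounded and Lipschitz in $(\sigma,h)$, uniformly for $0<\lambda\le\lambda_0$. Picard iteration therefore gives a unique solution on $[\lambda_*,\lambda_1]$, also when $\lambda_*=0$, with $\|h_j-\id\|\le C\lambda$. We choose $\lambda_1<\lambda_0$ so that $C\lambda_1$ is less than the radius of $\mathcal B$. Gronwall's inequality gives
$$\|h-\tilde h\|_{\A_\rho^2}+|t-\tilde t|\lec\|\sigma-\tilde\sigma\|_{\M_\rho^2}+|\lambda_*-\tilde\lambda_*|.$$
Since $\Psi_j\in\A_q$ is Lipschitz in $\nu$ and $\iota(K_1)=K_1$, this implies \eqref{stability}.

\subsection{Recovering the Stokes equation}
Use $t$ as the independent variable, so that $\dot\lambda=\Lambda$ and $\dot h_j=B_j\circ h_j$. For $t>0$ the maps $\Psi$ are $C^1$ in $t$ and holomorphic near $K_1$. By \eqref{split},
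$$N_\Psi(g)=\sigma_1(g\circ h_1)+\sigma_2(g\circ\iota\circ h_2).$$
By \eqref{conj}, both $h_1$ and $\iota\circ h_2$ move with the field $B_1$. Hence $\frac d{dt}N_\Psi(g)=N_\Psi(B_1g')$, and Proposition~\ref{moment} shows that we have a smooth solution.\qed

\section{The proof of Theorem~\ref{main}}\label{proof3}

\subsection{Existence}
Apply Theorem~\ref{stab} with $\sigma=\nu^0$ and $\lambda_*=0$, and let $T=t(\lambda_1)$. Along this solution $\|\nu-\nu^0\|\lec\lambda$, so
\begin{equation}\label{along}
\|\Psi_j-\Psi_j^0\|_{\A_q}\lec\lambda,\qquad s_\pm=\pm1+O(\lambda),\qquad e_\pm=1/R+O(\lambda).
\end{equation}
The interface is the union of the images of $\{|\alpha|\ge\lambda\}$ under $\Psi^{(1)}$ and $\Psi^{(2)}$, and on this set $\Psi^{(j)}=\Psi_j^0+O(\lambda)$. So the Hausdorff distance from $\partial\Omega(t)$ to $\partial\Omega_0$ is $O(\lambda)$. In particular $\Omega(t)$ lies in an $O(\lambda)$ neighborhood of $\Omega_0$. Its area is $\pi(\nu_1(1)+\nu_2(1))=|\Omega_0|$, so $|\Omega(t)\triangle\Omega_0|\to0$. This proves part 1.

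\subsection{The neck law}
Let $\theta(w)=|w|+\mu/|w|$, so that $\theta\ge2\lambda$. We call the set $\mu/\delta_1\le|w|\le\delta_1$ the neck zone, where $\delta_1$ is a small constant.

\subsubsection{The neck radius}
If $\delta$ is small compared with $\delta_1$, then $\Gamma_\pm(t)$ lie in the image of the neck zone. There, by \eqref{along},
$$\Psi(\alpha)=\alpha+\mu/\alpha+O(\theta^2).$$
Hence for $\pm\alpha>0$ we have $\pm\Re\Psi(\alpha)\ge\theta-C\theta^2\ge2\lambda-4C\lambda^2$. Also $\Psi(\pm\lambda)=\pm2\lambda+O(\lambda^2)$. Therefore
\begin{equation}\label{r}
r=2\lambda+O(\lambda^2).
\end{equation}

\subsubsection{The speed of the neck}
Let $a_\pm=\lambda s_\pm$. The function
$$W(w)=\frac{w^2\Psi'(w)}{(w-a_+)(w-a_-)}$$
is holomorphic in the neck zone. By \eqref{along}, its numerator and its denominator are both $w^2-\mu+O(\theta\cdot(|w|^2+\mu))$. Hence
\begin{equation}\label{W}
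W=1+O(\theta)
\end{equation}
for $|w|\notin(\lambda/2,2\lambda)$. By the maximum principle, \eqref{W} holds for $\lambda/2\le|w|\le2\lambda$ as well. Using \eqref{W} in the neck zone and \eqref{fouter} outside it, we get
$$\frac{f_1(\alpha)}{(1+\alpha^2)(\alpha^2+\mu^2)}=\frac{1+O(\min(1,\theta(\alpha)))}{2|\alpha-a_+||\alpha-a_-|},\qquad\alpha\in\R.$$
The error term contributes $O(\lambda\ell)$ to $\Lambda$ from each of the three regions $|\alpha|\le\lambda/2$, $\lambda/2\le|\alpha|\le2\lambda$ and $|\alpha|\ge2\lambda$. So by Lemma~\ref{A2},
$$\Lambda=\frac1{4\pi}\int_\R\frac{ds}{|s-s_+||s-s_-|}+O(\lambda\ell)=\frac{1+O(\lambda)}{2\pi}\log\frac{4R}\lambda.$$
Integrating $dt/d\lambda=1/\Lambda$ and using \eqref{r} gives the first formula in \eqref{law}. It implies $r=(t/\pi)(\log(1/r)+O(1))$, and the expansion of $r(t)$ follows.

\subsubsection{The curvature}
We have $\kappa=\Im(\Psi''/\Psi')/|\Psi'|$. For $|\alpha|\notin(\lambda/2,2\lambda)$ this is $O(1/\lambda)$, by \eqref{outer} and the formulas for $U_j$. Let $\lambda/2\le\alpha\le2\lambda$, and put $d=-\Im a_+=\lambda^2e_+$. By \eqref{W} and the Cauchy estimates, $W'/W=O(1)$. So
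$$\kappa=\frac{-d\,|\alpha-a_+|^{-2}+O(1)}{|\Psi'|},\qquad
|\Psi'|=\frac{2|\alpha-a_+|}\lambda\Big(1+O\Big(\lambda+\frac{|\alpha-a_+|}\lambda\Big)\Big),$$
and $|\Psi'|\approx|\alpha-a_+|/\lambda$. The maximum of $|\kappa|$ is therefore attained where $|\alpha-a_+|\lec d$, and it equals $\frac\lambda{2d^2}(1+O(\lambda))$. The same holds for $\alpha<0$. By \eqref{along} and \eqref{r} this is $4R^2r^{-3}(1+O(r))$, which proves part 2.

\subsection{Uniqueness}
We show that any coalescing solution is, at a sequence of times tending to $0$, one of the drops of Proposition~\ref{static}. Then we apply \eqref{stability}.

We use two classical theorems. By Mergelyan's theorem \cite[Theorem 20.5]{ru}, if a compact set has connected complement, then every function continuous on it and holomorphic in its interior is a uniform limit of polynomials. By Carath\'eodory's kernel theorem \cite[\S1.4]{po}, suppose that simply connected domains $D_k$ eventually contain each compact subset of a bounded simply connected domain $D$, and that each point of $\partial D$ is a limit of points of $\partial D_k$. Then Riemann mappings onto $D_k$, centered at a fixed point of $D$, converge along a subsequence to a Riemann mapping onto $D$, locally uniformly and together with their inverses.

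Let $\mathcal K$ be the set of holomorphic maps $\chi:\Omega_0\to\bar\Omega_0$ such that $\int_{\Omega_0}g\circ\chi\,dA=\int_{\Omega_0}g\,dA$ for all polynomials $g$.

\begin{lemma}\label{compact}
Every $\chi\in\mathcal K$ maps $\Omega_0$ into $\Omega_0$, and
\begin{equation}\label{each}
\int_{\chi^{-1}(\Omega_j)}g\circ\chi\,dA=\int_{\Omega_j}g\,dA
\end{equation}
for all $g$ continuous on $\bar\Omega_j$ and holomorphic in $\Omega_j$. There is $\rho_0\in[\rho_*,1)$ such that, for all $\chi\in\mathcal K$ and $l=1,2$, the set $\chi(\Psi_l^0(K_{\rho_*}))$ lies in the interior of $\Psi_1^0(K_{\rho_0})\cup\Psi_2^0(K_{\rho_0})$.
\end{lemma}

\begin{proof}
The complement of $\bar\Omega_0$ is connected. So the identity defining $\mathcal K$ holds for all $g$ continuous on $\bar\Omega_0$ and holomorphic in $\Omega_0$. For each $b\in\partial\Omega_0$ there is such a function $P_b$ with $P_b(b)=1$ and $|P_b|<1$ elsewhere. To get it, use the Riemann mapping on each drop whose boundary contains $b$, and extend by a constant to the other drop if $b\ne0$.

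Taking $g=P_b^m$ and letting $m\to\infty$ shows that $\{\chi=b\}$ has area zero. On each drop $\chi$ is constant or open, so $\chi(\Omega_0)\subset\Omega_0$. To obtain \eqref{each}, use the function $g(1-P_0^m)$, extended by zero to the other drop, and let $m\to\infty$.

Finally, $\mathcal K$ is compact for locally uniform convergence, by Montel's theorem and dominated convergence. So the union of all the sets $\chi(\Psi_l^0(K_{\rho_*}))$ is a compact subset of $\Omega_0$.
\end{proof}

Let $\tilde\Omega(t)$ be a coalescing solution, with flow $\chi_{s,t}$. By Definition~\ref{def}, for small $t$ the domain $\tilde\Omega(t)$ contains any given compact subset of $\Omega_0$, and lies in any given neighborhood of $\bar\Omega_0$.

\subsubsection*{Step 1. Transport from time zero}
Fix $t>0$. For $s<t/2$ the maps $\chi_{s,t}$ take values in the compact set $\chi_{t/2,t}(\overline{\tilde\Omega(t/2)})\subset\tilde\Omega(t)$. Let $s\to0$ along a subsequence in \eqref{transport}. We get a holomorphic map $\chi_t:\Omega_0\to\tilde\Omega(t)$ with
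\begin{equation}\label{zero}
\int_{\tilde\Omega(t)}g\,dA=\int_{\Omega_0}g\circ\chi_t\,dA.
\end{equation}
Choose $t_k\to0$ such that $\chi_{t_k}$ converges locally uniformly to a map $\chi$. By \eqref{zero}, $\chi\in\mathcal K$. Define $j(l)$ by $\chi(\Omega_l)\subset\Omega_{j(l)}$.

\subsubsection*{Step 2. Splitting the moments}
Let $\Phi_k:\HP\to\tilde\Omega(t_k)$ be the Riemann mapping with $\Phi_k(i)=z_1$ and $\Phi_k(i\mu_k)=z_2$, where $\mu_k=\lambda_k^2\in(0,1)$. Define $\Phi_k^{(j)}$ as in \S\ref{gauge}. Along a subsequence, $\Phi_k^{(j)}$ converges locally uniformly to a Riemann mapping $\hat\Psi_j:\HP\to\Omega_j$ with $\hat\Psi_j(i)=z_j$. Since $z_2\notin\Omega_1$, we have $\mu_k\to0$. Put
$$\psi_l^k=(\Phi_k^{(j(l))})^{-1}\circ\chi_{t_k}\circ\Psi_l^0,\qquad
\sigma_j^k(g)=\sum_{l:\,j(l)=j}\nu_l^0(g\circ\psi_l^k).$$
Then \eqref{zero} says that
\begin{equation}\label{splitk}
N_{\Phi_k}(g)=\sigma_1^k(g)+\sigma_2^k(g\circ\iota),\qquad\text{with }\mu=\mu_k.
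\end{equation}
The maps $\hat\Psi_j$ and $\Psi_j^0$ differ by a rotation of $\HP$ about $i$, and such a rotation preserves $K_{\rho_0}$. So by Lemma~\ref{compact}, $\psi_l^k$ converges uniformly on $K_{\rho_*}$ to a map into the interior of $K_{\rho_0}$. Since $\rho_0<\rho$, it follows that $\sigma_j^k$ converges in the norm of $\M_\rho$. By \eqref{each} the limit is $N_{\hat\Psi_j}$.

\subsubsection*{Step 3. The neck is at the contact point}
By \eqref{splitk} and Lemma~\ref{rep},
$$\Phi_k=C_k+\Phi_{k,1}+\Phi_{k,2}\circ\iota,\qquad\Phi_{k,j}=T(\sigma_j^k,\Phi_k^{(j)\prime}),$$
with $C_k$ constant. Moreover $\Phi_{k,j}\to T(N_{\hat\Psi_j},\hat\Psi_j')=\hat\Psi_j-\hat\Psi_j(0)$ in $\A_q$. Evaluating $\Phi_k$ at $i$ gives $C_k\to\hat\Psi_1(0)$. Evaluating it at $i\mu_k$ gives $C_k\to\hat\Psi_2(0)$. The only common point of $\partial\Omega_1$ and $\partial\Omega_2$ is $0$. Hence $\hat\Psi_j(0)=0$, and so $\hat\Psi_j=\Psi_j^0$. We have shown that
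\begin{equation}\label{conv}
\|\sigma^k-\nu^0\|_{\M_\rho^2}+\lambda_k\to0.
\end{equation}

\subsubsection*{Step 4. Conclusion}
Fix a large $k$. For $t\ge t_k$, let $\Phi(\cdot,t)$ be the Riemann mapping onto $\tilde\Omega(t)$ with
$$\Phi(i,t)=\chi_{t_k,t}(z_1),\qquad\Phi(i\mu(t),t)=\chi_{t_k,t}(z_2),\qquad 0<\mu(t)<1.$$
The field $B$ of Proposition~\ref{moment} satisfies $B(i)=0$ and $B(i\mu)=i\dot\mu$. By \eqref{normal} it equals $B_1$, and $\dot\lambda=\Lambda$. Let $h_j$ be the flow of $B_j$ starting at time $t_k$. By \eqref{transport}, \eqref{splitk} and \eqref{conj}, $N_\Phi$ has the form \eqref{split} with $\nu_j(g)=\sigma_j^k(g\circ h_j)$.

As long as $h\in\mathcal B$ and $\lambda\le\lambda_1$, Lemma~\ref{inj} shows that $\Phi$ equals $\Psi[\nu,\lambda]$ up to a rigid motion. The quantities $B_j$ and $\Lambda$ are unchanged by rigid motions, so $(h,t-t_k)$ solves \eqref{ode} with data $(\sigma^k,\lambda_k)$. The bound $\|h_j-\id\|\le C\lambda_1$ prevents $h$ from leaving $\mathcal B$. Denote this solution of \eqref{ode} by $\Psi^k(\lambda)$, $t^k(\lambda)$. We conclude that $\tilde\Omega(t_k+t^k(\lambda))$ is congruent to $\Psi^k(\lambda)(\HP)$ whenever $\lambda_k<\lambda\le\lambda_1$ and $t_k+t^k(\lambda)<\tilde T$.

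Now fix $\lambda>0$ with $t(\lambda)<\min(T,\tilde T)$, and let $k\to\infty$. By \eqref{stability} and \eqref{conv}, $t_k+t^k(\lambda)\to t(\lambda)$, and $\Psi^k(\lambda)\to\Psi(\lambda)$ uniformly on $K_1$. So $\tilde\Omega(t(\lambda))$ is congruent to $\Omega(t(\lambda))$. This proves part 3 and finishes the proof of Theorem~\ref{main}.\qed

\appendix

\section{Two elementary integrals}\label{app}

\begin{lemma}\label{A1}
Let $\gamma(s;\nu)$ be supported in a fixed bounded interval, with $\gamma$, $\partial_s\gamma$ and $D_\nu\gamma$ bounded. Let $x(\nu)$ and $e(\nu)$ be real and bounded, with bounded derivatives, and $e\approx1$. Then for $0<\lambda\le1/2$ the integral $I=\int\gamma(s;\nu)\,|s-x+i\lambda e|^{-1}ds$ satisfies $|I|+|D_\nu I|\lec\log(1/\lambda)$.
\end{lemma}

\begin{proof}
Write $I=\int\gamma(x+y;\nu)(y^2+\lambda^2e^2)^{-1/2}dy$. Since
$$|\partial_e(y^2+\lambda^2e^2)^{-1/2}|\le e^{-1}(y^2+\lambda^2e^2)^{-1/2},$$
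the integrand and its derivative in $\nu$ are $O((y^2+\lambda^2)^{-1/2})$. They vanish outside a bounded interval.
\end{proof}

\begin{lemma}\label{A2}
If $s_\pm=\pm1+O(\lambda)$ and $\Im s_\pm=-(\lambda/R)(1+O(\lambda))$, then
$$\int_\R\frac{ds}{|s-s_+||s-s_-|}=2(1+O(\lambda))\log\frac{4R}\lambda.$$
\end{lemma}

\begin{proof}
A real affine substitution makes $\Re s_\pm=\pm1$, at the cost of factors $1+O(\lambda)$. Let $m=\lambda/R$ and $y=s-1$. Up to another such factor, the integral over $s>0$ is
$$\int_{-1}^\infty\frac{dy}{(y+2)\sqrt{y^2+m^2}}.$$
For $|y|<1$ write $\frac1{y+2}=\frac12-\frac y{2(y+2)}$. The two terms contribute $\log\frac2m+O(m)$ and $\frac12\log\frac43+O(m)$. The range $y>1$ contributes $\frac12\log3+O(m)$. The sum is $\log\frac4m+O(m)$, and the integral over $s<0$ gives the same.
\end{proof}

\end{document}
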